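\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{rem}{Remark}
\newtheorem{cor}{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\Sn}{\mathbb S^n}
\newcommand{\e}{\epsilon}
\newcommand{\pf}[1]{\medskip\noindent{\bf Proof of #1.}\ }
\newcommand{\done}{\hfill$\Box$\medskip}
\begin{document}
\title{Existence and compactness theorems for the
$\sigma_k$-Nirenberg problem with $k<n/2$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

Using an idea of A. Li and Y.Y. Li \cite{LL1}, we prove a priori estimates
and existence theorems for conformal metrics on $\Sn$ with prescribed
$\sigma_k$-curvature, $2\le k<n/2$, with no symmetry or smallness
assumption. For $k=1$ such theorems are due to Bahri-Coron \cite{BC},
Chang-Gursky-Yang \cite{CGY}, Schoen-Zhang \cite{SZ}, Li \cite{L2} and
Chen-Lin \cite{CL}. The case $(n,k)=(4,2)$ was treated by Chang-Han-Yang
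\cite{CHY}, and the case $k\ge n/2$ by Li-Nguyen-Wang \cite{LNW1}. For
$2\le k<n/2$ the closest work is \cite{LNW2}, on axisymmetric solutions.
As far as we know, the problem without symmetry has remained open.

The idea taken from \cite{LL1} is to send the uncontrolled part of a
solution to one point by a Kelvin transform, to write the metric there as
$\xi^{-2}|dy|^2$, and to use the $k$-convexity of $\xi$. For
$k>(n+1)/2$ this is used in \cite{LL1} to extend $\xi$ across the point.
For $k<n/2$ we use it to measure how strongly the point acts on a bubble.
No Pohozaev identity is needed, so the proof applies to general operators.

For $n\ge3$ and $1\le k\le n$, let $\sigma_k$ be the $k$-th elementary
symmetric function on $\R^n$, and let
$\Gamma_k=\{\sigma_1>0,\dots,\sigma_k>0\}$. Assume that
\begin{equation}
\Gamma\ \mbox{is an open convex symmetric cone},\qquad
\Gamma_n\subset\Gamma\subset\Gamma_1,
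\label{G}
\end{equation}
\begin{equation}
f\in C^\infty(\Gamma)\cap C^0(\overline\Gamma)\
\mbox{is symmetric, concave, homogeneous of degree }1,
\label{f1}
\end{equation}
\begin{equation}
f=0\ \mbox{on}\ \partial\Gamma,\qquad f_{\lambda_j}>0\ \mbox{in}\ \Gamma,
\qquad f(1,\dots,1)=1.
\label{f2}
\end{equation}
Following Li-Nguyen \cite{LN1}, define $\mu\le n-1$ by
$(-\mu,1,\dots,1)\in\partial\Gamma$. We assume that
\begin{equation}
\mu>1,\qquad\mbox{and set}\qquad d:=n\,\frac{\mu-1}{\mu+1}.
\label{mu}
\end{equation}
For $\Gamma=\Gamma_k$ this means $k<n/2$ and $d=n-2k$. For a symmetric
matrix $M$ with eigenvalues $\lambda(M)$, we write $M\in\Gamma$ for
$\lambda(M)\in\Gamma$, and $f(M)$ for $f(\lambda(M))$.

Let $g_0$ be the round metric of $\Sn\subset\R^{n+1}$, and let $A_g$ be the
Schouten tensor of $g=v^{-2}g_0$, $v>0$. Then $2g^{-1}A_g$ equals
$$
E[v]:=2v\nabla^2v+(v^2-|\nabla v|^2)I.
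$$
Given a positive function $K\in C^{2,\alpha}(\Sn)$, $0<\alpha<1$, we study
\begin{equation}
f(E[v])=K,\quad E[v]\in\Gamma,\quad v>0,\qquad\mbox{on}\ \Sn.
\label{eq}
\end{equation}
By elliptic regularity, $C^2$ solutions belong to $C^{4,\alpha}$.

For $x\in\Sn$, let $\pi_x:\R^n\to\Sn\setminus\{-x\}$ be an inverse
stereographic projection with $\pi_x(0)=x$ and
$\pi_x^*g_0=4(1+|X|^2)^{-2}|dX|^2$. The following conditions on a critical
point $q$ of $K$ are of the type used in \cite{L2} and \cite{CL}. First,
there is $P_q\in C^1(\R^n)$, positively homogeneous of degree
$\beta_q\in[2,n)$, such that
\begin{equation}
\nabla P_q\ne0\ \mbox{in}\ \R^n\setminus\{0\},\qquad
\nabla(K\circ\pi_q)(X)=\nabla P_q(X)+o(|X|^{\beta_q-1})
\ \mbox{as}\ X\to0.
\label{K1}
\end{equation}
Second, for $\Phi_q(a):=\int_{\R^n}P_q(a+X)(1+|X|^2)^{-n}dX$,
\begin{equation}
\mbox{the critical values of $\Phi_q$ are all positive or all negative.}
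\label{K2}
\end{equation}
Let ${\cal K}^-$ be the set of those $q$ for which $\Phi_q$ has a negative
critical value.

Our first result is the a priori estimate.

\begin{thm}
Let $(f,\Gamma)$ satisfy (\ref{G})--(\ref{mu}), and let $K$ satisfy
(\ref{K1}) and (\ref{K2}) at every critical point. Assume that
$\beta_q>d/2$ for all $q\in{\cal K}^-$, and that
\begin{equation}
\frac1{\beta_q}+\frac1{\beta_{q'}}\ne\frac2d\qquad
\mbox{for all distinct}\ q,q'\in{\cal K}^-.
\label{nonres}
\end{equation}
Then all $C^2$ solutions of (\ref{eq}) satisfy
$\|\log v\|_{C^{4,\alpha}(\Sn)}\le C$, where $C$ depends only on
$(f,\Gamma)$, $\alpha$ and $K$.
\label{thm1}
\end{thm}

The total degree of the solutions, in the sense of \cite{L1}, is therefore
defined.

\begin{thm}
In the setting of Theorem \ref{thm1}, assume that
\begin{equation}
\frac1{\beta_q}+\frac1{\beta_{q'}}<\frac2d\qquad
\mbox{for all distinct}\ q,q'\in{\cal K}^-.
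\label{sub}
\end{equation}
Then the total degree of the solutions of (\ref{eq}) is
$$
-1+(-1)^n\sum_{q\in{\cal K}^-}{\rm ind}_q(\nabla K).
$$
If this number is not zero, then (\ref{eq}) has a solution.
\label{thm2}
\end{thm}

When $d<2$ the critical points need not be isolated.

\begin{thm}
Let $(f,\Gamma)$ satisfy (\ref{G})--(\ref{mu}) with $d<2$, and assume that
$|\nabla K|+|\Delta K|>0$ on $\Sn$. Then the estimate of Theorem \ref{thm1}
holds, and the total degree is $-1+(-1)^n\deg(\nabla K,\{\Delta K<0\})$.
If this number is not zero, then (\ref{eq}) has a solution.
\label{thm3}
\end{thm}

\begin{rem}
Both thresholds already appear in the axisymmetric problem \cite{LNW2}.
When the two poles are local maxima of order $\beta$, the degree of the
axisymmetric solutions changes at $\beta=n-2k$, and blow-up occurs for some
$K$ when $\beta<(n-2k)/2$. We do not treat equality in (\ref{nonres}) or
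the range $\beta_q\le d/2$, and we do not compute the degree when
(\ref{sub}) fails. For $\Gamma=\Gamma_1$ and linear $f$, Theorems
\ref{thm1} and \ref{thm2} go back to \cite{L2} and \cite{CL}.
\end{rem}

For the $\sigma_k$-curvature we obtain the following.

\begin{cor}
Let $2\le k<n/2$ and $0<K\in C^{2,\alpha}(\Sn)$. Assume (a) or (b).

(a) $n=2k+1$, $|\nabla K|+|\Delta K|>0$, and
$\deg(\nabla K,\{\Delta K<0\})\ne(-1)^n$.

(b) At every critical point $q$, (\ref{K1}) holds with
$P_q=\sum_ja_j(q)|X_j|^{\beta_q}$ and $\sum_ja_j(q)\ne0$. Moreover
$\beta_q>n-2k$ whenever $\sum_ja_j(q)<0$, and
$$
\sum_{q:\ \sum_ja_j(q)<0}(-1)^{\#\{j\,:\,a_j(q)<0\}}\ne(-1)^n.
$$

Then the set of metrics $g$ conformal to $g_0$ with
$\sigma_k(g^{-1}A_g)=K$ and $g^{-1}A_g\in\Gamma_k$ is nonempty and compact
in $C^4$.
\label{cor1}
\end{cor}

\pf{Theorem \ref{thm1}}
We use the chordal distance on $\Sn$ and denote its balls by $B(x,s)$.
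Euclidean balls are written $B_s(y)$, or $B_s$ if $y=0$. Three known facts
will be needed.

(A) On symmetric matrices, $\Gamma$ is an open convex cone which is stable
under addition of nonnegative matrices, and $f$ is monotone and concave
\cite{CNS}. Hence $f(M+N)\ge f(M)+f(N)$ on $\overline\Gamma$. The
derivative of $f$ at $I$ is $\frac1n{\rm tr}$, so that
$f(M)\le\frac1n{\rm tr}\,M$.

(B) If $v$ solves (\ref{eq}), $0<s\le1$, and $v\ge c_1s$ on $B(x,2s)$, then
$$
s|\nabla\log v|+s^2|\nabla^2\log v|\le C\qquad\mbox{on}\ B(x,s),
$$
where $C$ depends only on $c_1$, $(f,\Gamma)$ and a bound for
$\|\log K\|_{C^{2,\alpha}}$. See theorem 1.10 in \cite{L3} and theorem 1.20
in \cite{LL2}, as well as \cite{GW} and \cite{Ch}. If also $v(x)\le s/c_1$,
the Evans-Krylov and Schauder theorems give scale invariant $C^{4,\alpha}$
bounds for $\log(v/s)$ on $B(x,s/2)$.

(C) Let $0<\xi\in C^2(\R^n)$. If $2\xi D^2\xi-|\nabla\xi|^2I$ belongs to
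$\Gamma$ and $f$ of this matrix is constant, then $\xi=a+a'|X-X_0|^2$ with
$a,a'>0$, and the constant is $4aa'$. This is theorem 1.3 in \cite{LL3}.

\medskip
Set $K_t=1+t(K-1)$. Let $v_i$ solve (\ref{eq}) with $K_{t_i}$ in place of
$K$. We take $t_i=1$, except that when (\ref{sub}) holds we allow any
$t_i\in(0,1]$; this will be used for Theorem \ref{thm2}. At a minimum point
of $v_i$ we have $v_i^2\le K_{t_i}$. By (B), it suffices to derive a
contradiction from
\begin{equation}
\min_{\Sn}v_i\to0.
\label{blow}
\end{equation}
We pass to subsequences freely, and inequalities are meant for large $i$.
Positive constants $c,C$ do not depend on $i$, and $A\approx A'$ means
$cA\le A'\le CA$.

We begin with the rescalings of $K$. For a function $Q$ on $\R^n$ put
$$
{\cal I}(Q)=\int_{\R^n}\frac{Q(X)\,X}{(1+|X|^2)^{n+1}}\,dX,\qquad
{\cal I}_0(Q)=\int_{\R^n}\frac{Q(X)(|X|^2-1)}{(1+|X|^2)^{n+1}}\,dX.
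$$
Both vanish on constants. Fix $b\in(2,n)$ larger than all the $\beta_q$.
When $x_i\to q$ we choose $\pi_{x_i}=O_i\circ\pi_q$ with rotations
$O_i\to I$.

\begin{lem}
Let $x_i\to q$ in $\Sn$ and $0<\e_i\to0$. Along a subsequence there are
positive numbers $\hat\omega_i\to0$ such that
$$
Q_i(X):=\frac{K(\pi_{x_i}(\e_iX))-K(x_i)}{\hat\omega_i}
$$
satisfies $|Q_i|\le C(1+|X|)^b$ and converges locally uniformly to some
$Q$. If ${\cal I}(Q)=0$, then $q$ is a critical point of $K$,
$$
|x_i-q|\le C\e_i,\qquad \hat\omega_i\approx\e_i^{\beta_q},\qquad
{\cal I}_0(Q)\ne0,
$$
and ${\cal I}_0(Q)<0$ exactly when $q\in{\cal K}^-$.
\label{lemK}
\end{lem}

\pf{Lemma \ref{lemK}}
If $\nabla K(q)\ne0$, take $\hat\omega_i=\e_i$. Then $Q$ is linear and not
zero, so ${\cal I}(Q)\ne0$.

Let $q$ be critical, $\beta=\beta_q$, and $a_i=\pi_q^{-1}(x_i)$. Since
$|\nabla K(x)|\le C|x-q|^{\beta-1}$ on $\Sn$, the numerator of $Q_i$ is
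bounded by $C\e_i|X|(|a_i|+\e_i|X|)^{\beta-1}$. If $|a_i|/\e_i\to\infty$,
take $\hat\omega_i=\e_i|a_i|^{\beta-1}$. By (\ref{K1}),
$Q=\nabla P_q(\lim a_i/|a_i|)\cdot X$, and again ${\cal I}(Q)\ne0$.
Otherwise $a_i/\e_i\to a\in\R^n$. Taking $\hat\omega_i=\e_i^\beta$ we get
$Q=P_q(a+X)-P_q(a)$. Integration by parts and Euler's identity give
$$
2n\,{\cal I}(Q)=\nabla\Phi_q(a),\qquad
n\,{\cal I}_0(Q)=\beta\Phi_q(a)-a\cdot\nabla\Phi_q(a).
$$
The lemma now follows from (\ref{K2}).
\done

Let $x_i$ be a convergent sequence with $\nabla v_i(x_i)=0$ and
$v_i(x_i)\to0$. Set
$$
\e_i=\frac{v_i(x_i)}{\sqrt{K_{t_i}(x_i)}},\qquad
1+z_i=\frac{1+\e_i^2|X|^2}{1+|X|^2}\cdot
\frac{v_i(\pi_{x_i}(\e_iX))}{v_i(x_i)}.
$$
We call $x_i$ a {\it peak}, of scale $\e_i$, if $z_i\to0$ in $C^2$ on
bounded sets of $X$.

Peaks arise as follows. Suppose that
\begin{equation}
s_i:=v_i(x_i')\to0,\qquad v_i\ge s_i/2\ \ \mbox{on}\ B(x_i',N_is_i),
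\qquad N_i\to\infty.
\label{select}
\end{equation}
By (B) and (C), $s_i^{-1}v_i(\pi_{x_i'}(s_iX))$ converges in $C^2_{loc}$ to
a quadratic polynomial with a positive nondegenerate minimum. So $v_i$ has
a local minimum point $x_i$ with $|x_i-x_i'|\le Cs_i$ and
$\e_i\approx s_i$. Rescaling about $x_i$ and using (C) again, we see that
$x_i$ is a peak. In particular, (\ref{blow}) produces a peak.

Fix a peak $x_i\to q$. We make the Kelvin transform $y=X/|X|^2$, and put
$$
\Pi_i(y)=\pi_{x_i}(\e_iy/|y|^2),\qquad R(y)=(\e_i^2+|y|^2)^{1/2}.
$$
Then $\Pi_i$ maps $\R^n$ conformally onto $\Sn\setminus\{x_i\}$, and
\begin{equation}
|\Pi_i(y)-x_i|=\frac{2\e_i}{R(y)},\qquad
|\Pi_i(y)-\Pi_i(y')|=\frac{2\e_i|y-y'|}{R(y)R(y')}.
\label{dist}
\end{equation}
Define
\begin{equation}
\xi_i=\frac{R^2}2\cdot\frac{v_i\circ\Pi_i}{v_i(x_i)},\qquad
\bar\xi=\frac{1+|y|^2}2,\qquad \zeta_i=\xi_i-\bar\xi=\bar\xi z_i.
\label{xi}
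\end{equation}
The metric $\xi_i^{-2}|dy|^2$ equals $K_{t_i}(x_i)\Pi_i^*(v_i^{-2}g_0)$.
Hence the matrix
\begin{equation}
E_i:=2\xi_iD^2\xi_i-|\nabla\xi_i|^2I
=(1+2\zeta_i-2y\cdot\nabla\zeta_i-|\nabla\zeta_i|^2)I+2\xi_iD^2\zeta_i
\label{Ei}
\end{equation}
belongs to $\Gamma$, and $f(E_i)=h_i:=K_{t_i}\circ\Pi_i/K_{t_i}(x_i)$.
As in \cite{LL1} and lemma 6.3 in \cite{LL2}, it follows that
\begin{equation}
D^2\xi_i\in\Gamma\qquad\mbox{on}\ \R^n.
\label{convex}
\end{equation}
Let $\omega_i=t_i\hat\omega_i/K_{t_i}(x_i)$, with $\hat\omega_i$ from
Lemma \ref{lemK}. Then $h_i-1=\omega_iQ_i$, and
\begin{equation}
|h_i-1|\le C\min\{1,\omega_i|y|^{-b}\}\qquad\mbox{on}\ B_1.
\label{h}
\end{equation}
Let $\Sigma$ be the round sphere $(\R^n\cup\{\infty\},\bar\xi^{-2}|dy|^2)$.
We have $z_i\to0$ in $C^2_{loc}(\Sigma\setminus\{0\})$, and both $z_i$ and
$\nabla z_i$ vanish at $y=\infty$.

\begin{lem}
Along a subsequence, $z_i/\omega_i$ converges in
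$C^1_{loc}(\Sigma\setminus\{0\})$ to a function $Z\in L^1(\Sigma)$ with
$Z\le C|y|^{2-b}$ near $0$ and
\begin{equation}
\frac2n(\Delta_\Sigma+n)Z=Q+m\delta_0,\qquad m>0.
\label{Z}
\end{equation}
Moreover $q\in{\cal K}^-$, $|x_i-q|\le C\e_i$ and
$\omega_i\approx t_i\e_i^{\beta_q}$.
\label{lemZ}
\end{lem}

\pf{Lemma \ref{lemZ}}
Let $u_i=\xi_i^{-\frac{n-2}2}$, $\bar u=\bar\xi^{-\frac{n-2}2}$ and
$W_i=u_i-\bar u$. The inequality ${\rm tr}\,E_i\ge nh_i$ reads
\begin{equation}
-\Delta u_i\ge\frac{n(n-2)}4h_iu_i^{\frac{n+2}{n-2}},
\label{super}
\end{equation}
and $\bar u$ satisfies the corresponding equality with $1$ in place of
$h_i$. Put $\varrho=(|y|^2+\omega_i^{2/b})^{1/2}$. Considering the two
signs of $W_i$ separately and using (\ref{h}), we obtain
\begin{equation}
-\Delta W_i\ge-C_1\max\{-W_i,0\}-C_1\omega_i\varrho^{-b}
\qquad\mbox{on}\ B_1.
\label{W}
\end{equation}
Since $-\Delta\varrho^{2-b}\ge(b-2)(n-b)\varrho^{-b}$, there is a fixed
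$r_0\in(0,1)$ such that
$-\Delta\varrho^{2-b}-C_1\varrho^{2-b}\ge c\varrho^{-b}$ on $B_{r_0}$.

Let $M_i=\sup_{|y|\ge r_0}|z_i|$, and let $A$ be the maximum of
$-W_i\varrho^{b-2}$ on $\overline B_{r_0}$. If it is attained on the
boundary, then $A\le CM_i$. If it is positive and attained inside, then at
that point
$$
-C_1\omega_i\varrho^{-b}\le-\Delta W_i-C_1W_i
\le A(\Delta\varrho^{2-b}+C_1\varrho^{2-b})\le-cA\varrho^{-b},
$$
so $A\le C\omega_i$. Returning to (\ref{W}), we find $C_2$ such that
\begin{equation}
V_i:=W_i+C_2(M_i+\omega_i)\varrho^{2-b}\ \
\mbox{is nonnegative and superharmonic in}\ B_{r_0}.
\label{V}
\end{equation}

Thus $Z_i:=z_i/(M_i+\omega_i)$ is bounded above on compact subsets of
$\Sigma\setminus\{0\}$. On such sets $z_i\to0$ in $C^2$, so $Z_i$ solves a
linear equation whose coefficients converge uniformly to those of
$\frac2n(\Delta_\Sigma+n)$. Its right hand side is
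$\omega_iQ_i/(M_i+\omega_i)$. Since $Z_i(\infty)=0$, the Harnack inequality
and the $W^{2,p}$ estimates give $Z_i\to\hat Z$ in $C^1_{loc}$, where
$$
\frac2n(\Delta_\Sigma+n)\hat Z=\tau Q\ \ \mbox{on}\ \Sigma\setminus\{0\},
\qquad\tau=\lim\frac{\omega_i}{M_i+\omega_i}.
$$
By (\ref{V}), the function $-\frac{n-2}2\bar u\hat Z+C_2|y|^{2-b}$ is
nonnegative and superharmonic in $B_{r_0}\setminus\{0\}$, so it extends
superharmonically across $0$. Both $Q$ and $\Delta|y|^{2-b}$ are integrable
near $0$, because $b<n$. By the covariance of the conformal Laplacian,
$$
\hat Z\in L^1(\Sigma),\qquad
\frac2n(\Delta_\Sigma+n)\hat Z=\tau Q+\hat m\delta_0,\qquad\hat m\ge0.
$$
We test this equation with the first spherical harmonics $X_j/(1+|X|^2)$
and $(|X|^2-1)/(|X|^2+1)$, whose values at $y=0$ are $0$ and $1$. This
gives
\begin{equation}
\tau\,{\cal I}(Q)=0,\qquad 2^n\tau\,{\cal I}_0(Q)+\hat m=0.
\label{test}
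\end{equation}

If $\tau=0$, then $\hat m=0$, and $\hat Z$ is a first spherical harmonic.
It vanishes at $\infty$ together with its gradient, so $\hat Z=0$. But
$\tau=0$ also gives $\sup_{|y|\ge r_0}|\hat Z|=1$. Hence $\tau>0$, that is,
\begin{equation}
M_i\le C\omega_i.
\label{M}
\end{equation}
Take $Z=\hat Z/\tau$ and $m=\hat m/\tau$. The remaining assertions,
including $m\ne0$, follow from (\ref{test}) and Lemma \ref{lemK}.
\done

The next lemma bounds $\omega_i$ from below when there is a second
concentration. The exponent $d$ enters here, through (\ref{convex}).

\begin{lem}
Let $x_i$ be a peak, $x_i'\in\Sn$, and $D_i=|x_i'-x_i|$. Suppose that
$D_i/\e_i\to\infty$, $0<\e_i'\le D_i$, and $v_i\le C\e_i'$ on
$B(x_i',\e_i')$. Then
$$
\Big(\frac{\e_i\e_i'}{D_i^2}\Big)^{d/2}\le C\omega_i.
$$
\label{lemlow}
\end{lem}

\pf{Lemma \ref{lemlow}}
Let $y'=\Pi_i^{-1}(x_i')$ and $\ell=c\,\e_i\e_i'/D_i^2$, with $c$ small. By
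(\ref{dist}), $R(y')=2\e_i/D_i\to0$ and $\ell\le cR(y')$. Thus $y'\to0$,
$\ell\to0$, and $\Pi_i$ maps $B_\ell(y')$ into $B(x_i',\e_i')$. By
(\ref{xi}), $\xi_i\le C\ell$ on $B_\ell(y')$.

By (\ref{super}), $u_i$ is positive and superharmonic on $\R^n$. Comparison
with $|y-y'|^{2-n}$ gives $\xi_i\le C|y-y'|^2/\ell$ outside $B_\ell(y')$.
Therefore
$$
\xi_i\le\frac14\quad\mbox{on}\ B_\rho(y'),\qquad\rho:=c\sqrt\ell.
$$

Suppose that $\rho^d/\omega_i\to\infty$ along a subsequence. Let
$s=\theta\rho^{d/n}$, with a small constant $\theta$ to be chosen. Then
$$
s\to0,\qquad s/\rho\to\infty,\qquad s^n/\omega_i\to\infty,\qquad
\rho^{\mu-1}=(s/\theta)^{\mu+1}.
$$
By (\ref{V}) and (\ref{M}), $W_i\ge-C\omega_i^{2/b}$ on $B_{r_0}$. Since
$b<n$, it follows that $\zeta_i\le C\omega_i^{2/b}=o(s^2)$ there.

The function $w=\zeta_i+\frac12|y-y'|^2$ differs from $\xi_i$ by an affine
function, so $D^2w\in\Gamma$. Also $w\le-\frac18$ on $\partial B_\rho(y')$
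and $w\le3s^2$ on $\partial B_{2s}(y')$. On both spheres $w$ lies below
$$
\Theta=3s^2-\frac18\rho^{\mu-1}\big(|y-y'|^{1-\mu}-(2s)^{1-\mu}\big).
$$
The eigenvalues of $D^2\Theta$ are a positive multiple of
$(-\mu,1,\dots,1)\in\partial\Gamma$. At an interior maximum of $w-\Theta$
we would have $D^2\Theta\ge D^2w$, hence $D^2\Theta\in\Gamma$. So
$w\le\Theta$ in the annulus. For $\theta$ small this gives
$$
\zeta_i\le w\le(3-c\,\theta^{-\mu-1})s^2\le-s^2\qquad
\mbox{on}\ \partial B_s(y'),
$$
where $c$ depends only on $\mu$.

Hence $V_i\ge W_i\ge cs^2$ on $\partial B_s(y')$. By (\ref{V}),
$$
V_i\ge cs^n\big(|y-y'|^{2-n}-(r_0/2)^{2-n}\big)\qquad
\mbox{for}\ s\le|y-y'|\le r_0/2.
$$
On $|y|=r_0/4$ we have $V_i\le C\omega_i$, by Lemma \ref{lemZ} and
(\ref{M}). Thus $s^n\le C\omega_i$, a contradiction.
\done

For the opposite inequality we need barriers with several poles. Related
barriers were used in \cite{LN2} and \cite{LN3}. Let $\bar g$ be $g_0$ or
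the Euclidean metric. For $\Psi>0$ and $p=\nabla\log\Psi$, set
$$
S[\Psi]:=2\bar g^{-1}A_{\Psi^2\bar g}
=2\bar g^{-1}A_{\bar g}-2\nabla^2\log\Psi+2p\otimes p-|p|^2I.
$$
This does not change when $\Psi$ is multiplied by a constant. Our equations
read $f(S[1/v_i])=K_{t_i}v_i^{-2}$ and $f(S[1/\xi_i])=h_i\xi_i^{-2}$.
Consequently, if $S[\Psi]\in\Gamma$, then
\begin{equation}
f(S[\Psi])\le Cv_i^{-2}\quad
\mbox{at every interior local maximum of}\ \frac1{v_i\Psi},
\label{comp}
\end{equation}
and the same holds with $\xi_i$ in place of $v_i$. Let $\gamma=(\mu-1)/2$
and $c_0=f(-1,1,\dots,1)$. Both are positive by (\ref{mu}).

\begin{lem}
(i) Let $\Psi^\gamma=\sum_a\Psi_a^\gamma$ be a finite sum with
$S[\Psi_a]\in\Gamma$, and let $w_a=(\Psi_a/\Psi)^\gamma$. Then
$S[\Psi]\in\Gamma$ and $f(S[\Psi])\ge\sum_aw_af(S[\Psi_a])$.

(ii) Let $r$ be the distance to a point and let $0<\tau<2$. On $\R^n$ and
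on $\Sn$, $S[r^{-\tau}]\in\Gamma$ and
$f(S[r^{-\tau}])\ge c_0\tau(2-\tau)r^{-2}$ for $r>0$. On $\R^n$,
$S[e^{-r}]\in\Gamma$ and $f(S[e^{-r}])\ge c_0/r$ for $0<r\le1$.
\label{lembar}
\end{lem}

\pf{Lemma \ref{lembar}}
Let $e_a=\nabla\log(\Psi_a/\Psi)$. Differentiation gives $\sum w_ae_a=0$
and
$\nabla^2\log\Psi=\sum w_a(\nabla^2\log\Psi_a+\gamma\,e_a\otimes e_a)$.
Hence
$$
S[\Psi]=\sum_aw_aS[\Psi_a]
+\sum_aw_a\big(|e_a|^2I-2(1+\gamma)e_a\otimes e_a\big).
$$
The matrices in parentheses have eigenvalues $|e_a|^2(-\mu,1,\dots,1)$, so
(i) follows from (A).

On $\R^n$, the matrix $S[e^{-\psi(r)}]$ has the radial eigenvalue
$2\psi''+\psi'^2$ and the tangential eigenvalue $\psi'(2-r\psi')/r$. Their
sum is $2(r\psi')'/r$. If $r\psi'$ is nondecreasing with values in $(0,2)$,
it follows that $S\in\Gamma$ and $f(S)\ge c_0\psi'(2-r\psi')/r$. The choices
$\psi=\tau\log r$ and $\psi=r$ prove (ii) on $\R^n$.

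On $\Sn$, use stereographic coordinates $X$ which send the pole to
infinity. Then $r^2=4/(1+|X|^2)$, and $r^{-2\tau}g_0$ is a multiple of
$e^{-2\psi}|dX|^2$ with $\psi=\frac{2-\tau}2\log(1+|X|^2)$. We get the lower
bound $c_0\tau(2-\tau)/(1+|X|^2)$ relative to $|dX|^2$. Passing to $g_0$
multiplies it by $(1+|X|^2)^2/4$.
\done

\begin{lem}
Let $x_i$ be a peak and let $J\ge1$ be fixed. Let $y_1,\dots,y_J\in\R^n$
depend on $i$ and tend to $0$, one of them being equal to $0$. Put
$r_l=|y-y_l|$ and $r=\min_lr_l$. Let $0<\rho=\rho_i\to0$, and suppose that
for every $\delta\in(0,\frac12)$,
\begin{equation}
1/\xi_i\le C_\delta\,r^{-\delta}\qquad\mbox{on}\ B_1\cap\{r\ge\rho\}.
\label{rough}
\end{equation}
Then, for every $d'\in(0,d)$, we have $\omega_i\le\rho^{d'}$ for large $i$.
\label{lemup}
\end{lem}

\pf{Lemma \ref{lemup}}
Suppose that $\omega_i>\rho^{d'}$ along a subsequence. We shall show that
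the singularity of $Z$ carries no mass, contrary to (\ref{Z}). Choose
$\nu\in(1,\mu)$, $b'\in(\max\{b,\nu+1\},n)$ and $\delta\in(0,\frac12)$ with
\begin{equation}
(1-2\delta)\,b'\,\frac{\nu-1}{\nu+1}>d'.
\label{choice}
\end{equation}
Let $\rho'=\rho^{1-2\delta}$. We first prove that
\begin{equation}
\zeta_i\ge-o(1)\qquad\mbox{uniformly on}\ B_1\cap\{r\ge\rho'\}.
\label{unif}
\end{equation}
Define $\Psi$ by
$$
\Psi^\gamma=\sum_{l=1}^J\Big[\frac1Je^{-\gamma r_l}
+\Big(\frac{\rho^{1-\delta}}{r_l}\Big)^{(2-\delta)\gamma}\Big].
$$
The two terms belonging to the nearest $y_l$ have total weight at least
$1/J$. By Lemma \ref{lembar}, $f(S[\Psi])\ge c/r$ on
$B_{1/2}\cap\{r>0\}$. Since $r\le|y|$ and $2\delta<1$, (\ref{comp}) and
(\ref{rough}) show that for every small fixed $s$, the function
$1/(\xi_i\Psi)$ has no interior maximum in $B_s\cap\{r>\rho\}$.

On $\{r=\rho\}$ this function is at most $C\rho^{\delta(1-\delta)}$. On
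$\partial B_s$ it is at most $2e^s+o(1)$. Since $\Psi\le1+o(1)$ on
$\{r\ge\rho'\}$, we get $\xi_i\ge\frac12e^{-s}-o(1)$ on
$B_s\cap\{r\ge\rho'\}$. On $B_1\setminus B_s$ we have $\zeta_i\to0$. Letting
$s\to0$ proves (\ref{unif}).

We now use a finer barrier. For constants $\kappa>0$ and $\Lambda\ge1$, put
$$
\sigma=\Lambda\omega_i^{1/b'},\qquad
T(s)=\kappa\Big(\frac\sigma s\Big)^{\nu+1}
\Big(1+\frac s\sigma\Big)^{\nu+1-b'},\qquad
H(s)=\int_s^\infty s'\,T(s')\,ds'.
$$
Then $H'=-sT$ and $H''=aT$, where
$$
a=a(s)=\nu+(b'-1-\nu)\frac s{s+\sigma}\in[\nu,b'-1].
$$
Since $(s^2T)'=-(a-1)sT$, we have
\begin{equation}
(\nu-1)H\le s^2T\le(b'-2)H.
\label{HT}
\end{equation}
By (\ref{choice}), $\sigma^{\nu+1}\rho'^{\,1-\nu}\to\infty$. Hence
$\rho'<\sigma$ and $H(\rho')\to\infty$.

Write $T_l=T(r_l)$ and $-D^2[H(r_l)]=T_lN_l$. The eigenvalues of $N_l$ are
$(-a(r_l),1,\dots,1)$. We claim that there are $\eta,\kappa,c>0$,
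independent of $\sigma$, such that the matrix below lies in $\Gamma$ and
\begin{equation}
f\Big(I+\sum_lT_l(\lambda N_l-\eta I)\Big)\ge1+c\sum_lT_l
\qquad\mbox{for all}\ \lambda\in[\tfrac34,2].
\label{gain}
\end{equation}
By concavity it suffices to prove
$f(I+JT_l(\lambda N_l-\eta I))\ge1+cJT_l$ for each $l$. Choose $s_0$ so that
$a(s)\le(\nu+\mu)/2$ for $s\le s_0\sigma$. If $r_l\le s_0\sigma$ and $\eta$
is small, then $\lambda N_l-\eta I$ lies in a fixed compact subset of
$\Gamma$, and we use the superadditivity of $f$. If $r_l>s_0\sigma$, then
$T_l\le\kappa s_0^{-\nu-1}$, and
${\rm tr}(\lambda N_l-\eta I)\ge(n-b')/2$ for small $\eta$. For small
$\kappa$ the first order expansion of $f$ at $I$ applies. This proves
(\ref{gain}).

We have $T(|y|)\ge c\kappa\Lambda\min\{1,\omega_i|y|^{-b'}\}$, and one of
the $y_l$ is $0$. By (\ref{h}), we can fix $\Lambda$ so large that the right
hand side of (\ref{gain}) is larger than $h_i$ on $B_1$.

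Let $r_*\le\frac14$ be a small constant. Let $\theta\ge0$ be the least
number such that
$$
\zeta_i+\psi\ge0\ \ \mbox{on}\ \overline B_{r_*}\cap\{r>0\},\qquad
\psi:=\theta(1-2|y|^2)+\sum_lH(r_l).
$$
Suppose that $\theta>2\max_{\partial B_{r_*}}|\zeta_i|$ along a
subsequence. Then $\zeta_i+\psi$ vanishes at an interior point $y$ with
$r>0$. At this point $H(r)\le\psi=-\zeta_i<1$, so $r\ge\rho'$. By
(\ref{unif}), $\psi(y)\to0$. Thus $\theta\to0$, $H(r_l)\to0$ for all $l$,
and $2\xi_i(y)\in[\frac34,2]$. By (\ref{Ei}), at $y$,
$$
E_i\ge(1-2\psi+2y\cdot\nabla\psi-|\nabla\psi|^2+8\xi_i\theta)I
+2\xi_i\sum_lT_lN_l.
$$
Here $|\nabla\psi|^2\le32\theta^2|y|^2+2J\sum_lr_l^2T_l^2$. The terms
containing $\theta$ then add up to at least
$\theta(1-4|y|^2-32\theta|y|^2)\ge0$. By (\ref{HT}), the other terms are
controlled by
$$
H(r_l)+|y|r_lT_l+r_l^2T_l^2\le C\big(r_*^2+H(r_l)\big)T_l.
$$
So, for $r_*$ small,
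$$
E_i\ge I+\sum_lT_l(2\xi_iN_l-\eta I).
$$
By (\ref{gain}) we obtain $f(E_i)>h_i$ at $y$, which is false.

Therefore $\theta\le2\max_{\partial B_{r_*}}|\zeta_i|\le C\omega_i$, by
Lemma \ref{lemZ}. Also $H(s)\le C\omega_is^{2-b'}$ for all $s>0$. Dividing
$\zeta_i\ge-\psi$ by $\omega_i$ and passing to the limit, we get
$Z\ge-C|y|^{2-b'}$. Hence $|Z|\le C|y|^{2-b'}$ near $0$. Test (\ref{Z}) with
a standard cutoff function supported in $B_s$ and let $s\to0$. Since $b'<n$,
this gives $m=0$, a contradiction.
\done

We now collect all the peaks. From here on we omit the index $i$, and use
$j$ and $l$ to label different peaks.

\begin{lem}
Along a subsequence there are peaks $x_1,\dots,x_J$, $J\ge1$, with distinct
limits $q_j\in{\cal K}^-$ and scales $\e_1\ge\dots\ge\e_J$, such that for
every $\delta\in(0,\frac12)$,
\begin{equation}
\frac1{v(x)}\le C_\delta\sum_{l=1}^J
\Big(\frac{\e_l^{1-\delta}}{|x-x_l|^{2-\delta}}
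+\frac{\e_1^{1-\delta}}{|x-x_l|^{\delta}}\Big)\qquad\mbox{on}\ \Sn.
\label{global}
\end{equation}
\label{lemglobal}
\end{lem}

\pf{Lemma \ref{lemglobal}}
By Lemma \ref{lemZ}, the limit of a peak lies in the finite set
${\cal K}^-$. Choose a subsequence which carries the largest possible number
$J$ of peaks with distinct limits. Let $D(x)=\min_j|x-x_j|$. We claim that
\begin{equation}
v\ge cD\qquad\mbox{on}\ \Sn.
\label{isol}
\end{equation}
Otherwise the maximum points of $D/v$ satisfy (\ref{select}). They produce a
peak $x'$, of scale $\e'$, with $D(x')/\e'\to\infty$. Its limit is some
$q_j$, since $J$ is maximal. By Lemma \ref{lemZ},
$|x'-x_j|\le C(\e'+\e_j)$. It follows that $\e'=o(\e_j)$ and
$|x'-x_j|\le C\e_j$. Since $x_j$ is a peak, the last inequality gives
$v(x')\ge c\e_j$. This contradicts $v(x')\approx\e'$.

Next we claim that for every $\eta>0$ there is $N$ such that, for large
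$i$,
\begin{equation}
D\le\eta v\qquad\mbox{outside}\ \bigcup_jB(x_j,N\e_j).
\label{small}
\end{equation}
Otherwise there are points $x'$ and an index $j$ with $D(x')=|x'-x_j|$,
$D(x')/\e_j\to\infty$ and $v(x')\le D(x')/\eta$. By (\ref{isol}) and (B),
$v\le CD(x')$ on $B(x',D(x')/4)$. Lemma \ref{lemlow}, with $\e'=D(x')/4$,
gives $\e_j^{d/2}\le C\omega_j\le C\e_j^{\beta_{q_j}}$. This is impossible,
as $\beta_{q_j}>d/2$.

Let $\Psi^\gamma$ be the sum of the $\gamma$-th powers of the $2J$ terms in
(\ref{global}). The $q_j$ are distinct, so the two terms belonging to the
nearest peak have total weight at least $c$. By Lemma \ref{lembar},
$f(S[\Psi])\ge c_\delta D^{-2}$. For $\eta$ small, (\ref{comp}) and
(\ref{small}) show that $1/(v\Psi)$ attains its maximum in the closure of
one of the balls $B(x_j,N\e_j)$. There $v\ge c\e_j$ and $\Psi\ge c/\e_j$.
This proves (\ref{global}).
\done

Fix $j$, and use the coordinate $y$ and the function $\xi$ attached to the
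peak $x_j$. Put $y_j=0$, and $y_l=\Pi^{-1}(x_l)$ for $l\ne j$. By
(\ref{dist}), $R(y_l)\approx\e_j$. For $x=\Pi(y)$ we therefore have
$$
|x-x_j|=\frac{2\e_j}R,\qquad |x-x_l|\approx\frac{r_l}R\ \ (l\ne j),\qquad
\frac1\xi\approx\frac{\e_j}{R^2\,v(x)}.
$$
Since $R\ge\e_j$ and $R\ge r$, (\ref{global}) becomes
\begin{equation}
\frac1\xi\le C_\delta\,r^{-\delta}\Big[1+
\Big(\frac{\e_1\e_j}{R^2}\Big)^{1-\delta}
+\sum_{l\ne j}\Big(\frac{\e_j\e_l}{r^2}\Big)^{1-\delta}\Big].
\label{iny}
\end{equation}
There are two possibilities.

\noindent{\bf Case 1.}\ $J=1$.

\noindent{\bf Case 2.}\ $J\ge2$.

In Case 1 the bracket in (\ref{iny}) is at most $2$, so (\ref{rough}) holds
for every choice of $\rho$. Lemma \ref{lemup}, with $\rho=\omega_1^{4/d}$
and $d'=d/2$, gives $\omega_1\le\omega_1^2$. This contradicts
$0<\omega_1\to0$.

In Case 2 let $\rho=\sqrt{\e_1\e_2}$. For $j=1$ and $j=2$, the bracket in
(\ref{iny}) is bounded on $\{r\ge\rho\}$, so Lemma \ref{lemup} applies.
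Lemma \ref{lemlow} also applies to each of these two peaks, with the other
one as $x'$. Writing $\beta_j=\beta_{q_j}$, we obtain, for every
$d'\in(0,d)$,
$$
c\rho^d\le t\,\e_j^{\beta_j}\le C\rho^{d'},\qquad j=1,2.
$$
Let $s=1/\beta_1+1/\beta_2$. Since $t\le1$, the left inequalities give
$\rho^2\ge c\rho^{ds}$, so $s\ge2/d$. This is a contradiction when
(\ref{sub}) holds. Otherwise $t=1$, and the right inequalities give
$\rho^2\le C\rho^{d's}$ for every $d'\in(0,d)$. Hence $s=2/d$, contrary to
(\ref{nonres}).

So (\ref{blow}) cannot occur. This proves Theorem \ref{thm1}. It also shows
that, under (\ref{sub}), the estimate is uniform for the functions $K_t$,
$0<t\le1$.
\done

\pf{Theorem \ref{thm2}}
We let $t\to0$ and reduce to finite dimensions, following the scheme of
\cite{CY}, \cite{CGY}, \cite{L2} and \cite{LNW1}. For large $C_*$, let
${\cal O}$ be the set of positive $v\in C^{4,\alpha}(\Sn)$ with
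$$
\|\log v\|_{C^{4,\alpha}}<C_*,\qquad E[v]\in\Gamma,\qquad
{\rm dist}(\lambda(E[v]),\partial\Gamma)>1/C_*.
$$
By the uniform estimate, ${\cal O}$ contains all solutions for all $K_t$,
$0<t\le1$.

The degree of \cite{L1} for the map $v\mapsto f(E[v])-K_t$ on ${\cal O}$ is
homotopy invariant and additive, and it vanishes if there is no solution. A
nondegenerate solution contributes $(-1)^N$, where $N$ is the number of
positive real eigenvalues of the linearized operator, counted with algebraic
multiplicity. It suffices to compute the degree for small $t$.

By (C), the solutions for $t=0$ are
$$
v_p(x)=\sqrt{1+|p|^2}+p\cdot x,\qquad p\in\R^{n+1}.
$$
Let $g_p=v_p^{-2}g_0$. The linearized operator at $v_p$ is
$\dot v\mapsto\frac2n(\Delta_{g_p}+n)(\dot v/v_p)$. The functions
$\chi_j=\partial_{p_j}\log v_p$, $1\le j\le n+1$, form a basis of the kernel
of $\Delta_{g_p}+n$. Define
$$
G(p)=\int_{\Sn}Kv_p^{-n}\,dv_{g_0}.
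$$

We first study $G$ for large $|p|$. Write $p=-\frac12(\e^{-1}-\e)x$ with
$x\in\Sn$ and $0<\e<1$, and put $K^{x,\e}(X)=K(\pi_x(\e X))$. Then
$$
G=G(x,\e)=2^n\int_{\R^n}K^{x,\e}(X)(1+|X|^2)^{-n}dX.
$$
Differentiating the density $v_p^{-n}$, we see that $\nabla_xG=0$ exactly
when ${\cal I}(K^{x,\e})=0$, and that $\partial_\e G$ is a positive multiple
of ${\cal I}_0(K^{x,\e})$. The map $K\mapsto G(\cdot,\e)$ commutes with
rotations, so $G(\cdot,\e)\to|\Sn|K$ in $C^1(\Sn)$ as $\e\to0$.

Thus, for small $\e$, every critical point of $G(\cdot,\e)$ is close to a
critical point $q$ of $K$. By Lemma \ref{lemK} and dominated convergence,
$\partial_\e G\ne0$ at such a point, and $\partial_\e G<0$ exactly when
$q\in{\cal K}^-$. In particular $\nabla G\ne0$ for $|p|\ge L$, if $L$ is
large.

By Morse's formula \cite{M}, the degree of a vector field on a ball, without
zeros on the boundary, is $1$ minus the total index of its tangential part
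over the part of the boundary where it points inward. The field $-\nabla G$
points inward where $\partial_\e G<0$. Hence, for large $L$,
\begin{equation}
\deg(-\nabla G,\{|p|<L\},0)
=1-(-1)^n\sum_{q\in{\cal K}^-}{\rm ind}_q(\nabla K).
\label{degG}
\end{equation}

Increase $C_*$ so that $v_p\in{\cal O}$ for $|p|\le L$. Choose $L'>L$ so
that $v_p\notin\overline{\cal O}$ for $|p|\ge L'$. For each $p$, the linear
map $K\mapsto\nabla G(p)$ is onto, because the $\chi_j$ are independent. By
the transversality theorem, there is $\tilde K$ arbitrarily close to $K$ in
$C^{2,\alpha}$ whose function $\tilde G$ has only nondegenerate critical
points in $\{|p|\le L'\}$. We take $\tilde K$ so close that, for every $K'$
on the segment from $K$ to $\tilde K$, the corresponding function $G'$ has
no critical point in $\{L\le|p|\le L'\}$.

Consider (\ref{eq}) with right hand side $K'_t=1+t(K'-1)$. By (C) and the
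Schauder estimates, its solutions in $\overline{\cal O}$ approach the
compact set $\{v_p:p\in\R^{n+1}\}\cap\overline{\cal O}$ in $C^{4,\alpha}$ as
$t\to0$. They can therefore be written uniquely as $v=v_p(1+z)$, with
$|p|<L'$ and with $z$ small and orthogonal to the $\chi_j$ in $L^2(g_p)$.

By the implicit function theorem, the component of the equation orthogonal
to the $\chi_j$ has a unique small solution $z=z(p,t)$. It is $O(t)$,
together with its derivatives in $p$. The remaining equations are
$$
0=\int_{\Sn}\big(f(E[v])-K'_t\big)\chi_jv_p^{-n}\,dv_{g_0}
=\frac tn\,\partial_{p_j}G'(p)+O(t^2),
$$
where the error is $O(t^2)$ in $C^1$ as a function of $p$. For small $t$
they force $|p|<L$. So there is no solution on $\partial{\cal O}$, and we
may replace $K$ by $\tilde K$ without changing the degree.

For $\tilde K_t$ with $t$ small, the solutions in ${\cal O}$ are
nondegenerate and correspond to the critical points $p$ of $\tilde G$ in
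$\{|p|<L\}$. At $t=0$ the linearized operator has one positive eigenvalue,
and a semisimple zero eigenvalue of multiplicity $n+1$. By the reduced
equations, the latter splits, up to $o(t)$, into the eigenvalues of
$\frac tn{\cal M}^{-1}D^2\tilde G(p)$. Here
${\cal M}_{jl}=\int\chi_j\chi_lv_p^{1-n}dv_{g_0}$ is positive definite. So
this solution contributes $-{\rm sign}\det(-D^2\tilde G(p))$. The total
degree is therefore the negative of (\ref{degG}), as asserted.
\done

\pf{Theorem \ref{thm3}}
Put $\beta_q=2$ at all critical points, and
${\cal K}^-=\{\nabla K=0,\ \Delta K<0\}$. In Lemma \ref{lemK} take
$\hat\omega_i=\e_i|\nabla K(x_i)|+\e_i^2$. By Taylor's formula,
$|Q_i|\le C(1+|X|)^2$ and
$$
Q=e\cdot X+\frac\tau2D^2(K\circ\pi_q)(0)(X,X),\qquad
\tau=\lim\frac{\e_i^2}{\hat\omega_i},\qquad|e|=2(1-\tau).
$$
If ${\cal I}(Q)=0$, then $e=0$ and $\tau=1$. Hence $q$ is critical,
$\hat\omega_i\approx\e_i^2$, and ${\cal I}_0(Q)$ is a positive multiple of
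$\Delta K(q)\ne0$. Thus Lemmas \ref{lemK}--\ref{lemup} hold for all
$t_i\in(0,1]$, except for the assertion $|x_i-q|\le C\e_i$.

That assertion and the finiteness of ${\cal K}^-$ were used only to obtain
(\ref{isol}). We prove (\ref{isol}) directly with $J=1$, taking for $x_1$
the peak produced by the minimum points of $v$. If it fails, we obtain as
before a peak $x'$ with $|x'-x_1|/\e'\to\infty$, and now $\e'\ge c\e_1$.
Lemma \ref{lemlow} gives $\e_1^d\le C\omega_1\le C\e_1^2$, which is
impossible for $d<2$.

The rest of the proof of Lemma \ref{lemglobal}, and Case 1, give the
estimate uniformly for $0<t\le1$. The proof of Theorem \ref{thm2} then
applies, with the sum in (\ref{degG}) replaced by
$\deg(\nabla K,\{\Delta K<0\})$.
\done

\pf{Corollary \ref{cor1}}
Take $\Gamma=\Gamma_k$ and $f=\big(\sigma_k/\binom nk\big)^{1/k}$. They
satisfy (\ref{G})--(\ref{f2}); see \cite{CNS}. From
$$
\sigma_k(-\mu,1,\dots,1)=\binom{n-1}k-\mu\binom{n-1}{k-1}
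$$
we get $\mu=(n-k)/k>1$ and $d=n-2k$. The equation
$\sigma_k(g^{-1}A_g)=K$ is (\ref{eq}) with $K$ replaced by a constant
multiple of $K^{1/k}$. This replacement multiplies $\nabla K$ by a positive
function and each $P_q$ by a positive constant. It also preserves the sign
of $\Delta K$ at critical points.

In case (a), $d=1$ and Theorem \ref{thm3} applies.

In case (b), all $a_j(q)$ are nonzero by (\ref{K1}). For $w\in\R^n$,
$$
\partial_j\Phi_q(w)=\beta_qa_j(q)\int_{\R^n}
|X_j|^{\beta_q-2}X_j\,(1+|X-w|^2)^{-n}dX.
$$
Reflection in $\{X_j=0\}$ shows that the integral has the sign of $w_j$. So
$0$ is the only critical point of $\Phi_q$, and $\Phi_q(0)$ is a positive
multiple of $\sum_ja_j(q)$. Hence (\ref{K2}) holds, and
${\cal K}^-=\{q:\sum_ja_j(q)<0\}$. Moreover
${\rm ind}_q(\nabla K)={\rm ind}_0(\nabla P_q)=(-1)^{\#\{j:a_j(q)<0\}}$.
Finally, $\beta_q>d$ on ${\cal K}^-$ implies (\ref{sub}), so Theorems
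\ref{thm1} and \ref{thm2} apply.
\done

\end{document}
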